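\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\id}{\mathrm{id}}

\title[Circle diffeomorphisms without property A]
{A group of smooth circle diffeomorphisms without property A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two $C^\infty$ diffeomorphisms of the circle which generate a group without Yu's property A, that is, a non-exact group. This answers a question of Ozawa. The group is bi-orderable, and the generators can be taken arbitrarily close to the identity. We also obtain, for every prime $p$, a finitely generated residually $p$ group which is not exact. The construction is elementary and uses no small cancellation theory.
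\end{abstract}

\maketitle

\section{Introduction}

\textit{Property A} is a weak form of amenability due to G. Yu \cite{Yu}. For a finitely generated group, it is equivalent to the existence of an amenable action on a compact space \cite{HigsonRoe} and to exactness of the reduced group C$^*$-algebra \cite{OzawaExact}, and it implies the Novikov conjecture. Sako \cite{Sako} showed that it is also equivalent to the \textit{operator norm localization property} of Chen, Tessera, Wang, and Yu \cite{CTWY}. A central problem of the subject is to decide which groups have these properties.

Guentner, Higson, and Weinberger \cite{GHW} proved that all countable subgroups of linear groups and of connected Lie groups have property A. It is natural to ask whether this extends to diffeomorphism groups. In his address at the 2006 ICM, Ozawa \cite{OzawaICM} raised the question of exactness for groups of homeomorphisms, and of diffeomorphisms, of the circle. In this paper we answer both versions in the negative. We prove that \textit{there are two $C^\infty$ diffeomorphisms of the circle which generate a group without property A} (Theorem \ref{main}).

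The closest earlier results are the following.
\begin{itemize}
\item
Gromov \cite{Gromov} constructed the first groups without property A, using random labellings of expanders. See also Arzhantseva and Delzant \cite{AD}.
\item
Osajda \cite{OsajdaLabel} embedded graphs of large girth isometrically in Cayley graphs. Building on work with Arzhantseva \cite{AO}, he obtained a-T-menable groups without property A.
\item
Osajda \cite{OsajdaRF} constructed residually finite groups without property A, using theorems of Agol and Wise on cubulated hyperbolic groups.
\end{itemize}
These groups come from graphical small cancellation theory, which provides no invariant order and no action on a one-manifold. To our knowledge, no left-orderable group and no residually nilpotent group was known to fail property A. Our group of diffeomorphisms is bi-orderable, and we obtain residually $p$ examples on the way (Theorem \ref{resp}).

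The obstruction is the one found by Willett \cite{Willett}. The Cayley graph will contain finite graphs of minimal degree at least four and arbitrarily large girth, and the norms of their normalized adjacency operators cannot be localized. The proof has two parts.

In Sections \ref{sec:models} and \ref{sec:tower}, we produce such graphs in a group approximated by poly-$\ZZ$ groups. We map a free group to an extension of a right-angled Artin group and choose a random set of Artin generators. We then pass to another group of the same kind, in which the chosen generators generate a solvable group while enough paths remain non-trivial to repeat the step. This step is modelled on the special cube complexes of Haglund and Wise \cite{HW}, on Wise's malnormal special quotient theorem \cite{Wise}, and on the use of homology covers in \cite{AGS, AO, OsajdaLabel}. None of their results is needed.

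In Section \ref{sec:main}, we cut off the regular actions of the poly-$\ZZ$ groups, so that they become actions of iterated wreath products. These can be realized by diffeomorphisms close to the identity. The cutoff destroys relations, but we arrange that the cycles of each earlier graph generate only an abelian group. This is enough to retain the obstruction.

The last section contains comments on Thompson's group and on the questions left open.

\section{Preliminaries}

\subsection{Operator norm localization and graphs of large girth}
We equip a finitely generated group $G$ with a word metric $d$. An operator $a$ on $\ell_2(G)$ has \textit{propagation at most $R$} if $\langle a\delta_y,\delta_x\rangle=0$ whenever $d(x,y)>R$. We use property A through the following characterization.

\begin{theorem}[Theorem 4.1 and Proposition 3.1 of \cite{Sako}]\label{onl}
The group $G$ has property A if and only if, for all $0<c<1$ and $R>0$, there is $S>0$ with the following property. Every bounded operator $a$ on $\ell_2(G)$ of propagation at most $R$ admits a unit vector $\xi$ with $\mathrm{diam}(\mathrm{supp}\,\xi)\le S$ and $\|a\xi\|\ge c\|a\|$.
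\end{theorem}

We call a finite graph \textit{thick} if it has more than three times as many edges as vertices. A thick graph has a thick connected component. The next lemma is a form of the main result of \cite{Willett}. The subgraphs in it need not be isometrically embedded.

\begin{lemma}\label{girth}
If a Cayley graph of a finitely generated group $G$ has finite thick subgraphs of arbitrarily large girth, then $G$ does not have property A.
\end{lemma}

\begin{proof}
Given $S>0$, take a thick subgraph $Y$ whose girth exceeds the cardinality of a ball of radius $S+1$ in $G$. Deleting a vertex of degree at most three preserves thickness. We may therefore assume that every vertex $x$ of $Y$ has degree $d_x\ge4$ in $Y$. Let $a$ have the matrix coefficient $(d_xd_y)^{-1/2}$ at $(x,y)$ if $x,y$ are joined in $Y$, and $0$ otherwise. It has propagation $1$ and fixes the vector $\sum_{x\in Y}d_x^{1/2}\delta_x$. Thus $\|a\|\ge1$.

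Let $\xi$ have support of diameter at most $S$, and let $U$ be the $1$-neighborhood of this support. Then $U$ spans a forest in $Y$. Choose a root in each of its trees. For a vector $\eta$ supported in $U$ and an edge from a parent $x$ to a child $y$, we have
\[
\frac{2|\eta(x)\eta(y)|}{\sqrt{d_xd_y}}\le
\frac{|\eta(x)|^2}{\sqrt3\,d_x}+\frac{\sqrt3\,|\eta(y)|^2}{d_y}.
\]
After summation over the edges, the coefficient of $|\eta(x)|^2$ is at most
\[
\frac{d_x-1}{\sqrt3\,d_x}+\frac{\sqrt3}{d_x}\le\frac{\sqrt3}{2}.
\]
So the compression of the self-adjoint operator $a$ to $\ell_2(U)$ has norm at most $\sqrt3/2$. Hence $\|a\xi\|\le(\sqrt3/2)\|a\|\|\xi\|$. Since $S$ is arbitrary, Theorem \ref{onl} gives the conclusion.
\end{proof}

\subsection{Labelled graphs and holonomy}
Throughout the paper, $\FF$ is the free group on a set $\Sigma$ of $500$ elements. Suppose that a quotient $G$ of $\FF$ acts on a set from the right. The \textit{Schreier graph} has an edge labelled $s$ from $x$ to $xs$, for every point $x$ and every $s\in\Sigma$. The regular action gives the Cayley graph $\Cay(G)$. We write $T$ for the tree $\Cay(\FF)$.

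A \textit{walk} may traverse edges in either direction, and a \textit{path} is a walk without backtracking. Each walk has a label in $\FF$. Let $X$ be a connected subgraph of a Schreier graph, with a base vertex. The labels of the closed walks at this vertex form a subgroup $P(X)$ of $\FF$. Its image under a homomorphism from $\FF$ to a group is called the \textit{holonomy} of $X$ in that group. A change of the base vertex conjugates the holonomy.

\begin{lemma}\label{cover}
Let $G$ be a quotient of $\FF$, and let $X$ be a finite connected thick subgraph of a Schreier graph of $G$. Suppose that the holonomy of $X$ in $G$ is amenable, and that every path in $X$ of length between $1$ and $k$ has a non-trivial label in $G$. Then $\Cay(G)$ has a finite connected thick subgraph of girth greater than $k$.
\end{lemma}

\begin{proof}
Let $x_0$ be the base vertex. The map $g\mapsto x_0g$ is a covering from $\Cay(G)$ onto a component of the Schreier graph. Let $\widetilde X$ be the component of the preimage of $X$ containing $1$. Its girth is greater than $k$. The holonomy $P\le G$ acts freely on $\widetilde X$ by left multiplication, with quotient $X$.

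Choose a lift $\tilde x$ of each vertex $x$ of $X$. For an edge $e$ from $x$ to $y$, there is $g_e\in P$ such that the lifts of $e$ join $g\tilde x$ to $gg_e\tilde y$, where $g\in P$. For a finite set $E\subseteq P$, the vertices $g\tilde x$ with $g\in E$ span $\sum_e|E\cap Eg_e^{-1}|$ edges of $\widetilde X$. If $E$ is sufficiently invariant under right multiplication by the elements $g_e$, this subgraph is thick. Take a thick component.
\end{proof}

\subsection{Right-angled Artin groups and poly-$\ZZ$ groups}
A \textit{commutation graph} is a finite set $V$ with a reflexive symmetric relation $\sim$. Put $\st(v)=\{w\in V\mid w\sim v\}$. Note that $v\in\st(v)$. The associated right-angled Artin group is
\[
A(V)=\langle\, V\mid vw=wv\ \text{whenever}\ v\sim w\,\rangle .
\]
Only this presentation will be used.

A group $Q$ is \textit{poly-$\ZZ$} if it has a series $Q=Q^0\rhd Q^1\rhd\dots\rhd Q^h=1$ with infinite cyclic factors. Such groups are solvable. Their class is closed under subgroups and extensions.

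\section{Models and their refinements}\label{sec:models}

We fix a prime $p$. We first construct nilpotent quotients of $A(V)$ which separate certain words from products of three subgroups. They are variants of the Magnus representation of $A(V)$; compare \cite{DK}. It is essential that the order of the finite quotient is only exponential in the length of the words to be separated.

\begin{definition}
Let $V$ be a commutation graph, and let $u=v_1\cdots v_m$ be a word in the free monoid $V^*$.
\begin{itemize}
\item
The word $u$ is \textit{tight} if, whenever $i<j$ and $v_i=v_j$, there is $i<l<j$ with $v_l\not\sim v_i$.
\item
Let $v,w\in V$ and $Y\subseteq V$. The word $u$ is \textit{$(v,Y,w)$-linked} if it has a subsequence $z_1,\dots,z_l$, with at least one term outside $Y$, such that
\[
v\not\sim z_1,\quad z_1\not\sim z_2,\quad\dots,\quad z_{l-1}\not\sim z_l,\quad z_l\not\sim w .
\]
\end{itemize}
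\end{definition}

\begin{lemma}\label{magnus}
For every commutation graph $V$ there is an integer $b$ with the following property. For each $k\ge1$, there are homomorphisms
\[
\theta\colon A(V)\to N,\qquad N\to\bar N,
\]
where $N$ is poly-$\ZZ$ and $|\bar N|=p^{bk}$. The automorphism group of $V$ acts on $N$ and $\bar N$, and both maps are equivariant. Let $\bar\theta$ be their composition, and let $\bar N_Y$ be the subgroup generated by $\bar\theta(Y)$, for $Y\subseteq V$. If $u=v_1\cdots v_m$ is tight, $1\le m\le k$, and $g=v_1^{\pm1}\cdots v_m^{\pm1}$ with arbitrary signs, then
\begin{enumerate}
\item $\bar\theta(g)\ne1$;
\item if $u$ is $(v,Y,w)$-linked, then $\bar\theta(g)\notin\bar N_{\st(v)}\bar N_Y\bar N_{\st(w)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the language of tight words and the languages of $(v,Y,w)$-linked words, for all $v,Y,w$. These finitely many languages are regular. Indeed, the non-tight words form the set $\bigcup_vV^*\,v\,\st(v)^*\,v\,V^*$. Linked words are recognized by a non-deterministic automaton which guesses the subsequence, remembering its last term and whether a term outside $Y$ has occurred. Each of the languages is invariant under interchanging two consecutive letters $x,y$ with $x\sim y$.

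Declare words $u,u'$ equivalent if, for all words $\alpha,\beta$, the words $\alpha u\beta$ and $\alpha u'\beta$ belong to the same languages in our list. This is a congruence, and the quotient monoid $M$ is finite, because a regular language has a finite syntactic monoid \cite{Eilenberg}. The automorphisms of $V$ permute the languages, so they act on $M$. Tightness and linkedness depend only on the class in $M$.

The non-tight classes span an ideal of the monoid ring $\ZZ M$. Let $B$ be the quotient ring. The tight classes form a $\ZZ$-basis of $B$. Let $b$ be their number. The images $x_v\in B$ of the letters satisfy $x_v^2=0$, and $x_vx_w=x_wx_v$ if $v\sim w$.

Let $N$ be the group of elements of $B[t]/(t^{k+1})$ with constant term $1$, where $t$ is a central variable. Its filtration by powers of $t$ has factors isomorphic to $\ZZ^b$, so $N$ is poly-$\ZZ$. Let $\bar N$ be the reduction of $N$ modulo $p$. Define $\theta(v)=1+tx_v$, and note that $\theta(v^{-1})=1-tx_v$.

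The coefficient of $t^m$ in $\theta(g)$ is, up to sign, the basis element given by the class of $u$. This proves (1). Every coefficient of an element of $\bar N_{\st(v)}\bar N_Y\bar N_{\st(w)}$ is a linear combination of classes of words in $\st(v)^*\,Y^*\,\st(w)^*$. Such a word is not $(v,Y,w)$-linked. Indeed, $z_1$ cannot lie in the first block and $z_l$ cannot lie in the last, so the whole subsequence would lie in the middle block. This proves (2).
\end{proof}

\begin{definition}
A \textit{model} consists of the following data:
\begin{itemize}
\item an epimorphism $q\colon\FF\to Q$ onto a poly-$\ZZ$ group;
\item a quotient $\bar Q$ of $Q$ which is a finite $p$-group;
\item a commutation graph $V$ with a left action of $\bar Q$ by automorphisms;
\item an element $v_s\in V$ for each $s\in\Sigma$.
\end{itemize}
\end{definition}

The groups $\FF$ and $Q$ act on $V$ through $\bar Q$. A model defines a homomorphism
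\[
\rho\colon\FF\to A(V)\rtimes Q,\qquad\rho(s)=v_s\,q(s).
\]
It also defines a coloring $c$ of the edges of $T$: the edge from $g$ to $gs$ has the color $gv_s$. The coloring is $\FF$-equivariant and descends to $\Cay(\bar Q)$. Let $e_1,\dots,e_m$ be the edges of the path from $1$ to $g$. Put $v_i=c(e_i)$, and let $\epsilon_i=\pm1$ record the direction in which $e_i$ is traversed. Then
\begin{equation}\label{word}
\rho(g)=v_1^{\epsilon_1}\cdots v_m^{\epsilon_m}\,q(g).
\end{equation}

Given a model, a subset $\Omega\subseteq V$, and an integer $k\ge1$, we now define a new model, called the \textit{$(\Omega,k)$-refinement}. Take $N$, $\bar N$, and $\theta$ from Lemma \ref{magnus}. Define
\[
q'\colon\FF\to N\rtimes Q,\qquad q'(s)=\theta(v_s)\,q(s).
\]
Let $Q'$ be the image of $q'$, and let $\bar Q'$ be the image of $Q'$ in $\bar N\rtimes\bar Q$. Then $Q'$ is poly-$\ZZ$, and $\bar Q'$ is a $p$-group with
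\begin{equation}\label{order}
|\bar Q'|\le p^{bk}|\bar Q|.
\end{equation}
Let $V'$ be the set of pairs
\[
[h,v]=(h\bar N_{\st(v)},v),\qquad h\in\bar N,\ v\in V.
\]
We declare that $[h,v]\sim[h',w]$ if
\[
h^{-1}h'\in\bar N_{\st(v)}\,\bar N_{\kappa\Omega}\,\bar N_{\st(w)}
\quad\text{for some }\kappa\in\bar Q.
\]
This relation is well defined, reflexive, and symmetric. It is invariant under the action of $\bar N\rtimes\bar Q$ given by $(h_0\kappa)[h,v]=[h_0\kappa(h),\kappa v]$. Finally, put $v'_s=[1,v_s]$.

We write $\rho'$ and $c'$ for the homomorphism and the coloring of the refinement. For the path in \eqref{word}, we have
\begin{equation}\label{newcolor}
c'(e_i)=\bigl[\bar\theta(v_1^{\epsilon_1}\cdots v_{i-1}^{\epsilon_{i-1}}),\,v_i\bigr].
\end{equation}
This holds for both signs of $\epsilon_i$, since $v_i\in\st(v_i)$. In particular, edges with different old colors have different new colors.

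\begin{lemma}\label{refine}
The $(\Omega,k)$-refinement has the following properties.
\begin{enumerate}
\item We have $\ker\rho\subseteq\ker\rho'\subseteq\ker q'\subseteq\ker q$.
\item If $X$ is a connected subgraph of $\Cay(\bar Q)$ with all its colors in $\Omega$, then $\rho'(P(X))$ is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the first inclusion of (1) needs a proof. Define
\[
\Phi\colon A(V)\rtimes Q\to A(V')\rtimes(N\rtimes Q)
\]
to be the identity on $Q$ and to send $v\in V$ to $[1,v]\,\theta(v)$. Suppose that $v\sim w$. Then $\theta(v)$ and $\theta(w)$ commute, and each of them fixes both $[1,v]$ and $[1,w]$. Moreover $[1,v]\sim[1,w]$. Hence $\Phi(v)$ and $\Phi(w)$ commute. The formula is also $Q$-equivariant, so $\Phi$ is a homomorphism. We have $\rho'=\Phi\circ\rho$, which proves (1).

For (2), let $\kappa$ be the base vertex of $X$ and put $Y=\kappa^{-1}\Omega$. If $g\in P(X)$, the path from $1$ to $g$ has all its old colors in $Y$. By \eqref{newcolor}, its new colors belong to
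\[
Z=\{[h,v]\mid h\in\bar N_Y,\ v\in Y\}.
\]
Any two elements of $Z$ are related by $\sim$, so $Z$ generates an abelian subgroup of $A(V')$. By \eqref{word} for the refinement, this subgroup contains $\rho'(P(X)\cap\ker q')$. The quotient of $\rho'(P(X))$ by $\rho'(P(X)\cap\ker q')$ is a subgroup of the solvable group $Q'$.
\end{proof}

\section{A tower of poly-$\ZZ$ groups}\label{sec:tower}

The purpose of this section is to prove the following.

\begin{proposition}\label{tower}
For $n\ge1$, there are epimorphisms $q_n\colon\FF\to Q_n$ onto poly-$\ZZ$ groups, finite $p$-quotients $\bar Q_n$ of $Q_n$, and connected thick subgraphs $X_n\subseteq\Cay(\bar Q_n)$ such that:
\begin{enumerate}
\item the kernels of the $q_n$ form a decreasing sequence;
\item every path in $X_n$ of length between $1$ and $n$ has a non-trivial label in $\bar Q_{n+1}$;
\item the holonomy of $X_n$ in $G_0=\FF/\bigcap_m\ker q_m$ is solvable.
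\end{enumerate}
\end{proposition}

We shall refine models repeatedly. A refinement may collapse paths whose colors stay for a long time in one translate of $\Omega$. We keep a list of such paths, so that later graphs can avoid them.

Let $\mathcal F$ be a set of paths of positive length in $T$, invariant under $\FF$ and under reversal. Its members are called \textit{forbidden}. A path is \textit{allowed} if it has no forbidden subpath. A path is \textit{admissible} if it is a concatenation of two allowed paths, possibly of length zero. Subpaths of allowed paths are allowed, and subpaths of admissible paths are admissible.

\begin{definition}\label{stage}
A \textit{stage} is a model together with such a set $\mathcal F$ and integers $1\le L\le r$ satisfying the following conditions. Here $e_1,e_2,\dots$ are the successive edges of an arbitrary admissible path.
\begin{itemize}
\item[(a)] If $1\le j-i\le2r$, then $c(e_i)\ne c(e_j)$.
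\item[(b)] If $L\le j-i\le2L$, then $c(e_i)\not\sim c(e_j)$.
\item[(c)] The edges of a forbidden path have distinct colors.
\item[(d)] We have $\sum_\gamma|\gamma|\,100^{-|\gamma|}<1$, where $\gamma$ runs over the forbidden paths starting at $1$, and $|\gamma|$ is the length.
\end{itemize}
A subset $\Omega\subseteq V$ is \textit{thin} if there is a constant $C$ such that, for every $\ell$ and every vertex $x$ of $T$, at most $C\,40^\ell$ allowed paths of length $\ell$ start at $x$ and have all their colors in $\Omega$.
\end{definition}

In a stage, \textit{the color word of every admissible path is tight}. Indeed, if $i<j$ and $c(e_i)=c(e_j)$, then $j-i>2L$ by (a), and $c(e_{i+L})\not\sim c(e_i)$ by (b).

\begin{lemma}\label{next}
Let $\Omega$ be a thin set in a stage. There are $\mathcal F'$ and $L'$ such that, for every sufficiently large $r'$, the $(\Omega,2r')$-refinement with $\mathcal F'$, $L'$, $r'$ is a stage, and
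\[
|\bar Q'|\exp(1-2^{r'})\le10^{-3}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal F'$ consist of $\mathcal F$ and all the allowed paths of length $\ell$ whose colors lie in a single translate $\kappa\Omega$, where $\kappa\in\bar Q$. Since $\bar Q$ is a quotient of $\FF$, at most $|\bar Q|\,C\,40^\ell$ of the added paths start at $1$. We fix $\ell$ so large that (d) holds for $\mathcal F'$. Put $L'=2\ell+2L$ and let $r'\ge L'$. By \eqref{order}, the displayed inequality holds for all large $r'$.

Consider a path which is admissible for $\mathcal F$. By equivariance we may assume that it starts at $1$. In the notation of \eqref{word}, for $i<j$ put
\[
u_{ij}=v_{i+1}\cdots v_{j-1}\in V^*,\qquad
g_{ij}=v_{i+1}^{\epsilon_{i+1}}\cdots v_{j-1}^{\epsilon_{j-1}}\in A(V).
\]
The word $u_{ij}$ is tight.

Suppose that $1\le j-i\le2r'$ and $c'(e_i)=c'(e_j)$. By \eqref{newcolor}, we have $v_i=v_j$ and $\bar\theta(g_{ij})\in\bar N_{\st(v_i)}$. As $v_iu_{ij}v_j$ is tight, $u_{ij}$ contains a letter $z\not\sim v_i$. So $u_{ij}$ is $(v_i,\emptyset,v_i)$-linked, which contradicts Lemma \ref{magnus}(2). This proves (a), even for the paths admissible for $\mathcal F$. It also proves (c) for the added forbidden paths. For the old ones, (c) is inherited.

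Now suppose that the path is admissible for $\mathcal F'$ and that $L'\le j-i\le2L'$. Fix $\kappa\in\bar Q$. The subpath $e_{i+L},\dots,e_{j-L}$ has more than $2\ell$ edges, so it has a subpath of length $\ell$ which is allowed for $\mathcal F'$. By the definition of $\mathcal F'$, there is an index $l$ with
\[
i+L\le l\le j-L,\qquad v_l\notin\kappa\Omega .
\]
Every integer which is at least $L$ is a sum of integers in $[L,2L]$. Hence there is an increasing sequence of indices from $i$ to $j$, passing through $l$, with all steps in $[L,2L]$. By (b) for the old stage, $u_{ij}$ is $(v_i,\kappa\Omega,v_j)$-linked. Its length is less than $2r'$, so Lemma \ref{magnus}(2) gives
\[
\bar\theta(g_{ij})\notin\bar N_{\st(v_i)}\,\bar N_{\kappa\Omega}\,\bar N_{\st(v_j)}.
\]
This holds for every $\kappa$. By \eqref{newcolor}, we get $c'(e_i)\not\sim c'(e_j)$, which is (b).
\end{proof}

The next lemma supplies thin sets. It uses the deletion method of Erd\H{o}s \cite{Erdos}.

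\begin{lemma}\label{random}
Suppose that a stage satisfies $|\bar Q|\exp(1-2^r)\le10^{-3}$. Then there are a thin set $\Omega\subseteq V$ and a connected thick subgraph $X\subseteq\Cay(\bar Q)$ such that all the colors of $X$ lie in $\Omega$, and every path in $X$ lifts to an allowed path in $T$.
\end{lemma}

\begin{proof}
Put each element of $V$ in $\Omega$ independently with probability $1/100$. Call an edge \textit{open} if its color is in $\Omega$, and call a path open if all its edges are open.

We begin with a standard estimate. Consider a rooted tree in which each vertex has at most $1000$ children, and let its edges be open independently with probability $1/100$. Let $Z$ be the number of open paths of length $k$ from the root. We claim that
\begin{equation}\label{moment}
\mathbb E\,e^{\lambda Z}\le\exp(20^k\lambda)\qquad\text{if }0\le20^k\lambda\le1 .
\end{equation}
This is clear for $k=0$. By induction and the inequality $e^y-1\le2y$ for $0\le y\le1$, we have
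\[
\mathbb E\,e^{\lambda Z}\le
\Bigl(1+\frac{\exp(20^{k-1}\lambda)-1}{100}\Bigr)^{1000}\le\exp(20^k\lambda).
\]

For $x\in\FF$, let $Z_x$ be the number of open allowed paths of length $r$ starting at $x$. The allowed paths of length at most $r$ from $x$ form a subtree of $T$. Any two of its edges lie on an admissible path of length at most $2r$. By (a), the edges of this subtree have distinct colors, so they are open independently. Applying \eqref{moment} with $k=r$ and $\lambda=20^{-r}$, we obtain
\[
\mathbb P(Z_x>40^r)\le\exp(1-2^r).
\]
The variable $Z_x$ depends only on the image of $x$ in $\bar Q$. Hence the event $\mathcal E$ that $Z_x\le40^r$ for all $x$ has probability at least $1-10^{-3}$. On this event $\Omega$ is thin, with $C=1000^r$, as one sees by dividing a path into pieces of length $r$ and a remainder.

Take the subgraph of $\Cay(\bar Q)$ consisting of all the vertices and the open edges. Delete the images of all the edges of all open forbidden paths. Let $H$ be the remaining graph, and let $m(H)$ be its number of edges. Every path in $H$ lifts to an allowed path.

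The expected number of open edges in $\Cay(\bar Q)$ is $5|\bar Q|$. By (c), a forbidden path $\gamma$ is open with probability $100^{-|\gamma|}$. Its image in $\Cay(\bar Q)$ is determined by its label and the image of its initial vertex. By (d), the expected number of deleted edges is therefore less than $|\bar Q|$. Thus $\mathbb E\,m(H)>4|\bar Q|$. Since $m(H)\le500|\bar Q|$, the complement of $\mathcal E$ contributes at most $|\bar Q|/2$ to this expectation. So some outcome in $\mathcal E$ has $m(H)>3|\bar Q|$. Let $X$ be a thick component of this $H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
We start with the model
\[
Q=\ZZ^\Sigma,\qquad\bar Q=(\ZZ/p^2\ZZ)^\Sigma,\qquad V=\bar Q\times\Sigma,\qquad v_s=(0,s),
\]
where $\sim$ is equality and $\bar Q$ acts by translation. The color of an edge is just its image in $\Cay(\bar Q)$. This graph has no loops or multiple edges. Hence we get a stage with $\mathcal F=\emptyset$ and $L=r=1$. Applying Lemma \ref{next} to the thin set $\emptyset$, we obtain a stage satisfying the hypothesis of Lemma \ref{random}. We call it stage $1$.

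Suppose that stage $n$, with data $q_n$, $Q_n$, $\bar Q_n$, $\rho_n$, satisfies this hypothesis. Lemma \ref{random} gives $\Omega_n$ and $X_n$. Lemma \ref{next} gives stage $n+1$, whose model is the $(\Omega_n,2r_{n+1})$-refinement. We choose $r_{n+1}\ge n$. The new stage again satisfies the hypothesis of Lemma \ref{random}.

Assertion (1) follows from Lemma \ref{refine}(1). Let $g$ be the label of a path in $X_n$ of length between $1$ and $n$. The path from $1$ to $g$ is allowed in stage $n$, so its color word is tight. By \eqref{word} and Lemma \ref{magnus}(1), the image of $g$ in $\bar Q_{n+1}\le\bar N\rtimes\bar Q_n$ has a non-trivial first coordinate. This proves (2).

By Lemma \ref{refine}(1), we have $\ker\rho_{n+1}\subseteq\ker\rho_m\subseteq\ker q_m$ for all $m\ge n+1$. Thus $G_0$ is a quotient of $\rho_{n+1}(\FF)$. Assertion (3) follows from Lemma \ref{refine}(2).
\end{proof}

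\begin{theorem}\label{resp}
For every prime $p$, there is a finitely generated group without property A which is residually a finite $p$-group.
\end{theorem}

\begin{proof}
Let $G$ be the image of $\FF$ in $\prod_n\bar Q_n$. It is a quotient of $G_0$, and each $\Cay(\bar Q_n)$ is a Schreier graph of $G$. By Proposition \ref{tower}, Lemma \ref{cover} applies to $X_n$ with $k=n$. Lemma \ref{girth} completes the proof.
\end{proof}

\section{Main theorem}\label{sec:main}

For a compact interval $I$ with non-empty interior, let $\mathcal D(I)$ be the group of $C^\infty$ diffeomorphisms of $\mathbb R$ which are the identity outside $I$. It is a topological group in the $C^\infty$ topology. Identifying $I$ with an arc, we regard $\mathcal D(I)$ as a subgroup of $\mathrm{Diff}^\infty_+(S^1)$.

\begin{theorem}\label{main}
Every neighborhood of the identity in $\mathcal D(I)$ contains two elements which generate a bi-orderable group without property A. In particular, $\mathrm{Diff}^\infty_+(S^1)$ has a two-generator subgroup which is not exact.
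\end{theorem}

The groups $Q_n$ cannot be used directly, because nilpotent groups of $C^2$ diffeomorphisms of a compact interval are abelian \cite{PT}. We replace them by iterated wreath products. For $x\in\ZZ^h$, write $x_{<i}=(x_1,\dots,x_{i-1})$. Let $W_h$ be the group of permutations of $\ZZ^h$, acting from the right, of the form
\begin{equation}\label{triangular}
(x_i)_{i=1}^h\longmapsto\bigl(x_i+f_i(x_{<i})\bigr)_{i=1}^h,
\end{equation}
where every $f_i\colon\ZZ^{i-1}\to\ZZ$ has \textit{finite support}. Then $W_0$ is trivial, and $W_h$ is the restricted wreath product $W_{h-1}\wr\ZZ$. In particular, $W_h$ is solvable and bi-orderable.

Before proving the theorem, we give two lemmas. The first one passes from a poly-$\ZZ$ group to $W_h$.

\begin{lemma}\label{cutoff}
Let $q\colon\FF\to Q$ be an epimorphism onto a poly-$\ZZ$ group, and let $D\ge1$. There are an identification of the set $Q$ with some $\ZZ^h$ and a homomorphism $\sigma\colon\FF\to W_h$ with the following properties.
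\begin{enumerate}
\item If $x\in Q$ has word length at most $D$, then $x\,\sigma(s)=x\,q(s)$ for all $s\in\Sigma$.
\item Let $Y$ be a connected subgraph of a Schreier graph of $\FF$, of diameter at most $D$ in its own graph metric. If $q(P(Y))$ is trivial, then $\sigma(P(Y))$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a series $Q=Q^0\rhd\dots\rhd Q^h=1$ with infinite cyclic factors, and choose $t_i\in Q^{i-1}$ generating $Q^{i-1}/Q^i$. Identify $x\in\ZZ^h$ with $t_h^{x_h}\cdots t_1^{x_1}$. The first $i$ coordinates then parametrize the coset space $Q^i\backslash Q$. Right multiplication by $q(s)$ has the form \eqref{triangular}, with functions $f_{s,i}$ whose supports may be infinite.

For $y\in\ZZ^i$, let $|y|$ be the least word length of an element in the corresponding coset. Then $|x_{<i}|$ is non-decreasing in $i$. Right multiplication by an element of length at most $D$ changes it by at most $D$. Put
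\[
R_i=(2D+1)(h-i+1).
\]
Define $\sigma(s)\in W_h$ by \eqref{triangular}, using $f_{s,i}(x_{<i})$ if $|x_{<i}|\le R_i$, and $0$ otherwise. Since $R_i\ge D$ for $1\le i\le h$, assertion (1) holds.

To prove (2), fix $x\in\ZZ^h$. Let $i=i(x)$ be the least index with $|x_{<i}|>R_i-D$, and put $i=h+1$ if there is none. Let $w$ be the label of a walk in $Y$ starting at the base vertex. Since $q(P(Y))$ is trivial, $q(w)$ depends only on the end of the walk, and has length at most $D$. Therefore
\[
|(x\,q(w))_{<j}|\le R_j\qquad\text{for all }j<i .
\]
So at every point $x\,q(w)$, the permutations $\sigma(s)$ and $q(s)$ have the same effect on the first $i-1$ coordinates. Both induce permutations of $\ZZ^{i-1}$. It follows by induction on the length of the walk, whose edges may be traversed in either direction, that
\begin{equation}\label{agree}
(x\,\sigma(w))_{<i}=(x\,q(w))_{<i}.
\end{equation}

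If $i=h+1$, this shows that $\sigma(P(Y))$ fixes $x$. Suppose that $i\le h$. For $j>i$, equation \eqref{agree} gives
\[
|(x\,\sigma(w))_{<j}|\ge|(x\,q(w))_{<i}|>R_i-2D>R_j .
\]
Hence the coordinates after the $i$-th never change along the walk. The $i$-th coordinate changes by an integer depending only on $w$ and $x_{<i}$. If the walk is closed, the first $i-1$ coordinates return to their initial values, by \eqref{agree}.

All the points of the line through $x$ in the $i$-th coordinate direction have the same index $i$. We have shown that $\sigma(P(Y))$ preserves this line and acts on it by translations. Thus the commutator subgroup of $\sigma(P(Y))$ fixes every $x$.
\end{proof}

Wreath products are well known to act smoothly on the interval; see for instance \cite{Navas}. We need such actions close to the identity.

\begin{lemma}\label{smooth}
For every finite set $E\subseteq W_h$ and every open neighborhood $\mathcal U$ of the identity in $\mathcal D(I)$, there is an injective homomorphism $\iota\colon W_h\to\mathcal D(I)$ with $\iota(E)\subseteq\mathcal U$.
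\end{lemma}

\begin{proof}
We use induction on $h$, for all intervals at once. The case $h=0$ is trivial. Write the elements of $W_{h-1}\wr\ZZ$ as $((w_k)_{k\in\ZZ},m)$. Let $a$ be the time-$t$ map of a non-zero smooth vector field supported in $I$. Choose $t>0$ so small that $a^m\in\mathcal U$ for every $m$ occurring in $E$. Take a compact interval $J\subseteq I$ with non-empty interior whose images $a^k(J)$, $k\in\ZZ$, are pairwise disjoint. For any embedding $\iota'\colon W_{h-1}\to\mathcal D(J)$, the formula
\[
\iota\bigl((w_k)_k,m\bigr)=\Bigl(\prod_ka^k\iota'(w_k)a^{-k}\Bigr)a^m
\]
defines an embedding of $W_h$. Only finitely many non-trivial $w_k$ occur in $E$. If $\iota'$ sends them close enough to the identity, then $\iota(E)\subseteq\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the notation of Proposition \ref{tower}. By Lemma \ref{cover}, applied to $G_0$ and $X_n$, there is a finite connected thick subgraph $Y_n\subseteq\Cay(G_0)$ of girth greater than $n$. After a translation, $Y_n$ contains $1$. Its holonomy is trivial in $G_0$, and hence in every $Q_m$.

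For each $n$, choose $m$ so large that $G_0\to Q_m$ is injective on the vertices of $Y_n$. Choose $D$ which bounds the diameters of $Y_1,\dots,Y_n$. Lemma \ref{cutoff}, applied to $q_m$ and $D$, gives a homomorphism $\sigma_n\colon\FF\to W_{h_n}$ such that
\begin{itemize}
\item $Y_n$ is isomorphic, as a labelled graph, to a subgraph of the Schreier graph of $\sigma_n$;
\item $\sigma_n(P(Y_j))$ is abelian for every $j\le n$.
\end{itemize}
Let $G$ be the image of $\FF$ in $\prod_nW_{h_n}$ under $(\sigma_n)_n$. It is bi-orderable, by the lexicographic order on the product.

The graph $Y_j$ is a subgraph of a Schreier graph of $G$. Its paths of length between $1$ and $j$ are not closed, so their labels are non-trivial in $G$. Its holonomy in $G$ is contained in
\[
\prod_{n<j}W_{h_n}\times\prod_{n\ge j}\sigma_n(P(Y_j)).
\]
The first factor is solvable and the second is abelian. By Lemmas \ref{cover} and \ref{girth}, the group $G$ does not have property A.

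Next we embed $G$ in $\mathcal D(J)$, for an arbitrary compact interval $J$ with non-empty interior. Fix $k\ge1$ and $0<\epsilon<1$. Choose pairwise disjoint compact intervals $J_n\subseteq J$ with non-empty interiors. By Lemma \ref{smooth}, there are embeddings $\iota_n\colon W_{h_n}\to\mathcal D(J_n)$ with
\[
\|\iota_n(\sigma_n(s))-\id\|_{C^{k+n}}\le2^{-n}\epsilon\qquad(s\in\Sigma).
\]
The series
\[
g_s=\id+\sum_{n\ge1}\bigl(\iota_n(\sigma_n(s))-\id\bigr)
\]
converges with all its derivatives, and $\|g_s-\id\|_{C^k}\le\epsilon$. In particular $g_s'>0$, so $g_s\in\mathcal D(J)$. It acts as $\iota_n(\sigma_n(s))$ on $J_n$ and fixes every other point. Hence $s\mapsto g_s$ defines an embedding of $G$, with generators as close to the identity as we like.

It remains to reduce the number of generators, by the standard wreath product argument. Choose $a\ne\id$ in the given neighborhood of the identity in $\mathcal D(I)$, and choose $J\subseteq I$ with pairwise disjoint images under the powers of $a$. Embed $G$ in $\mathcal D(J)$ with generators $g_1,\dots,g_{500}$ so close to the identity that
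\[
f=\prod_{i=1}^{500}a^{2^i}g_ia^{-2^i}
\]
lies in the given neighborhood. The group $\Gamma=\langle a,f\rangle$ is a subgroup of $\langle a,G\rangle\cong G\wr\ZZ$, so it is bi-orderable.

The element $f_i=a^{-2^i}fa^{2^i}\in\Gamma$ acts as $g_i$ on $J$, and is supported in the union of the intervals $a^{2^l-2^i}(J)$. The non-zero differences $2^l-2^i$ are distinct. Hence, for $i\ne j$, the supports of $f_i$ and $f_j$ meet only within $J$, and $[f_i,f_j]=[g_i,g_j]$. Conjugation by $f_i$ agrees with conjugation by $g_i$ on $G$. It follows that $\Gamma$ contains $[G,G]$.

Exactness of countable groups passes to subgroups and to extensions \cite{KW}. Since $G$ is not exact and $G/[G,G]$ is abelian, $[G,G]$ is not exact. Therefore $\Gamma$ is not exact, and it does not have property A.
\end{proof}

\section{Comments and remaining questions}

The group $G$ of the last proof acts faithfully by compactly supported $C^\infty$ diffeomorphisms on every manifold of positive dimension. To see this, replace the intervals by balls in a coordinate chart. In Lemma \ref{smooth}, use a vector field $\varphi\,\partial/\partial x_1$, where $\varphi\ge0$ is a bump function. The coordinate $x_1$ is non-decreasing along its flow, so a sufficiently small ball on which $\varphi>0$ has disjoint images under the powers of the time-$t$ map. The rest of the argument is unchanged.

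Thompson's group $F$ contains $F\wr\ZZ$ \cite{GS}. Hence it contains every finite product of the groups $W_h$. The group $G$ is therefore a subgroup of a direct power of $F$, and it is a limit, in the space of marked groups, of solvable subgroups of $F$. The proof of Lemma \ref{girth} shows that for $c=9/10$ and $R=1$, no single $S$ works in Theorem \ref{onl} for all the $500$-generator subgroups of $F$ with their own word metrics. This does not decide whether $F$ has property A, since the generators of these subgroups have unbounded length in $F$.

We leave two further questions open. The first is whether every countable group of real-analytic circle diffeomorphisms has property A; our construction depends on disjoint supports. The second is whether every countable subgroup of $\mathrm{Diff}^\infty_+(S^1)$ embeds coarsely into Hilbert space; see \cite{YuSurvey}. Graphs of large girth do not by themselves obstruct such an embedding \cite{AGS}.

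\end{document}
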